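\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\T{\mathbb{T}}
\def\F{\mathcal{F}}
\def\M{\mathcal{M}}
\def\LL{\mathcal{L}}
\def\OO{\mathcal{O}}
\def\eps{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}

\title{Minimal tori accumulating on an elliptic minimal torus and self-shrinking tori without rotational symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Sigma$ be a minimal torus in a Riemannian three-manifold. We ask whether other minimal tori accumulate on $\Sigma$ as graphs over its finite coverings. We prove that they do if $\Sigma$ is elliptic and nondegenerate and its Jacobi potential has nonzero mean, unless its second fundamental form satisfies three explicit identities. This is a Birkhoff--Lewis theorem for minimal tori in which the hypotheses involve only the induced metric, the second fundamental form and the Jacobi operator. The twist condition is proved by continuing the interaction of two Jacobi fields to infinity along the complex Fermi curve. We deduce that $\R^3$ contains infinitely many noncongruent immersed self-shrinking tori which are not surfaces of revolution. They converge to Angenent's torus.
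\end{abstract}

\section{Introduction and statement of the results}

Let $\Sigma$ be an embedded two-sided minimal torus in a smooth connected Riemannian three-manifold $M$, with unit normal $\nu$ and second fundamental form $A$. We write $\Sigma=\R^2/\Lambda$, with induced metric $e^{2\omega}|dx|^2$. If $u$ is a small function on $\R^2$, the normal graph $x\mapsto\exp_x(u(x)\nu(x))$ is minimal exactly when $u$ solves a quasilinear elliptic equation with periodic coefficients,
\begin{equation}\label{eq}
\M(u)=0 .
\end{equation}
Its linearization at $u=0$ is the Jacobi operator
\[
H=-\Delta+V,\qquad V=-e^{2\omega}\big(|A|^2+\Ric(\nu,\nu)\big).
\]
A solution which is periodic under a sublattice of finite index of $\Lambda$ gives an immersed minimal torus. We ask whether \eqref{eq} has arbitrarily small nonzero solutions of this kind. On a fixed covering without Jacobi fields there are none. Hence in general the degree of the covering has to tend to infinity.

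\begin{definition}
Consider the characters $\chi:\Lambda\to\mathbb S^1$ for which $H\psi=0$ has a nonzero solution with $\psi(x+\gamma)=\chi(\gamma)\psi(x)$ for all $\gamma\in\Lambda$. We say that $\Sigma$ is \textbf{hyperbolic} if there is no such character, and \textbf{elliptic} if there are infinitely many.
\end{definition}

For a hyperbolic torus the answer is negative. Indeed, a sequence of nonzero solutions tending to $0$ in $C^2$ gives, after normalization and translation, a bounded nonzero solution of $H\psi=0$. Shnol's theorem and Floquet theory then produce a character (see \cite{Ku}).

For closed geodesics the elliptic case is the subject of the Birkhoff--Lewis theorem \cite{BL,Mo}. That theorem requires a twist condition on the nonlinear terms of the return map, and the condition cannot be dropped. For example, the equator of the metric $dt^2+c^2\cos^2t\,d\theta^2$ with $c$ irrational is elliptic, its iterates are nondegenerate, and no other closed geodesic stays near it.

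For minimal tori, the results that we know use integrability, symmetry or an external parameter. Min-max theory gives infinitely many minimal surfaces in every closed three-manifold \cite{So}, but not of a prescribed genus. In the round sphere, integrable systems give many minimal tori \cite{Hi,Ca}. Jacobi fields which exist only on a multiple covering were used by L.~Hauswirth and R.~Rodiac \cite{HR} to obtain bifurcations of catenoids as their height varies, and by R.~Bettiol and P.~Piccione to obtain bifurcations of Clifford tori in the ellipsoids
\[
\mathbb S^3_a=\{(z,w)\in\C^2;\ |z|^2/a^2+|w|^2=1\}.
\]

\begin{theorem}[\cite{BP}]\label{thBP}
For all $a>0$, with at most one exception, $\mathbb S^3_a$ contains infinitely many noncongruent immersed minimal tori invariant under a circle action.
\end{theorem}

We also use Jacobi fields on coverings, but our metric is fixed and need not have any symmetry. We need two more definitions.

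\begin{definition}
We say that $\Sigma$ is \textbf{nondegenerate} if one of the following holds.
\begin{itemize}
\item[(N1)] No finite covering of $\Sigma$ has a nonzero Jacobi field.
\item[(N2)] $\Sigma$ is invariant under a nontrivial connected group of isometries of $M$, and no nonzero Jacobi field on $\Sigma$ is invariant under this group.
\end{itemize}
\end{definition}

For a generic smooth metric every minimal torus satisfies (N1), by the bumpy metrics theorem of B.~White \cite{Wh2}.

We denote by $\av f$ the mean of a periodic function for the measure $dx$. In the coordinates $x$ the shape operator is $\left(\begin{smallmatrix}\mu_1&\mu_2\\ \mu_2&-\mu_1\end{smallmatrix}\right)$, and we set $\mu=\mu_1+i\mu_2$. Up to a constant factor, $e^{2\omega}\bar\mu\,dz^2$ is the Hopf differential of $\Sigma$. If $\Sigma$ is nondegenerate then $H^{-1}\mu$ is defined, among invariant functions in case (N2).

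\begin{definition}
A nondegenerate torus is \textbf{exceptional} if it satisfies all three identities
\begin{equation}\label{exc}
\av\mu=0,\qquad \av{\mu\,H^{-1}\mu}=0,\qquad \av{\bar\mu\,H^{-1}\mu}=-\tfrac12\av{e^{-2\omega}} .
\end{equation}
\end{definition}

We can now state our results.

\begin{theorem}\label{main}
Let $\Sigma$ be elliptic, nondegenerate and not exceptional, and assume that $\int_\Sigma(|A|^2+\Ric(\nu,\nu))\neq0$. Then there are nonzero solutions $u_n$ of \eqref{eq}, each periodic under a sublattice of finite index of $\Lambda$, such that $u_n\to0$ uniformly with all derivatives. Their graphs are immersed minimal tori with pairwise distinct images, and no nonzero Killing field of $M$ is tangent to any of them.
\end{theorem}

By the Gauss equation the integral is positive when $M$ has positive scalar curvature. Ellipticity and the failure of \eqref{exc} can be checked as follows.

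\begin{proposition}\label{crit}
Let $\Sigma$ be nondegenerate, with $\int_\Sigma(|A|^2+\Ric(\nu,\nu))>0$.
\begin{itemize}
\item[1)] In case (N2), $\Sigma$ is elliptic. In case (N1), it is elliptic if the Morse index of some covering of degree $d$ differs from $d$ times that of $\Sigma$.
\item[2)] $\Sigma$ is not exceptional if $\av\mu\ne0$, or if $\mu$ is a constant multiple of a real function, or if the Morse index of $\Sigma$ is at most two.
\end{itemize}
\end{proposition}

In particular a totally geodesic torus is never exceptional. For such tori, in contrast with closed geodesics, nothing is required of the nonlinear terms.

Our main application concerns self-shrinkers of the mean curvature flow, which are the minimal surfaces of $(\R^3,e^{-|X|^2/4}|dX|^2)$. S.~Angenent \cite{An} found an embedded self-shrinking torus of revolution, now known to be unique \cite{Du,PW,Fi}. G.~Drugan and S.~Kleene \cite{DK} found infinitely many immersed ones. Recently S.~Palasek \cite{Pa} gave a computer-assisted construction of an embedded self-shrinking torus which is not a surface of revolution. We know of no other example of a self-shrinking torus in $\R^3$ without rotational symmetry, even immersed.

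\begin{theorem}\label{shr}
There are infinitely many noncongruent immersed self-shrinking tori in $\R^3$ which are not surfaces of revolution. They are normal graphs over finite coverings of Angenent's torus, and they converge smoothly to it.
\end{theorem}

\begin{theorem}\label{sph}
\begin{itemize}
\item[1)] Every ellipsoid $\mathbb S^3_a$ and every Berger sphere contains infinitely many noncongruent immersed minimal tori without continuous symmetry.
\item[2)] Every bumpy metric in a $C^\infty$ neighborhood of the round metric of $\mathbb S^3$ admits infinitely many immersed minimal tori with distinct images.
\end{itemize}
\end{theorem}

\textbf{Remark:} By point 1), no ellipsoid is an exception to the existence of infinitely many minimal tori. We do not decide whether the exception in Theorem \ref{thBP} occurs for invariant tori. In point 2), bumpy means that no closed immersed minimal surface has a nonzero Jacobi field.\\

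The solutions are superpositions of two small Bloch waves. The amplitudes of the waves shift their wave vectors, and we use this shift to make the wave vectors rational. There are two difficulties. The first is to show that the shift is nondegenerate, although the waves are not explicit. The shift is analytic on the complex Fermi curve of $H$, so it is enough to compute it at infinity, where only $\mu$, $V$ and $\omega$ matter. The structure of the Fermi curve at infinity is due to I.~Krichever \cite{Kr} and to J.~Feldman, H.~Kn\"orrer and E.~Trubowitz \cite{FKT}. Exponentially growing Jacobi fields were used to test the nonlinear terms of the minimal surface equation in the inverse problem studied in \cite{CLLT}.

The second difficulty is that a large covering has many other almost Jacobi fields. We keep them away from resonance by choosing the two periods one after the other. The last step is a variational Lyapunov--Schmidt reduction, as in the Birkhoff--Lewis theorems of \cite{BBV} and \cite{BB}.

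Section 2 contains the facts that we need on the Fermi curve. We prove the twist condition in section 3 and build approximate solutions in section 4. The coverings are chosen in section 5. Theorem \ref{main} is proved in section 6, and the other statements in section 7.

\section{Preliminaries}

In sections 2 to 6 the hypotheses of Theorem \ref{main} are in force. In particular $\av V\ne0$.

\subsection{Notations and definitions}

In a fixed tubular neighborhood of $\Sigma$ the metric is $dt^2+g_t$. We use the following notations.
\begin{itemize}
\item[*] $\Gamma\supset\Lambda$ is the closed group of translations of $\R^2$ which preserve all the $g_t$. A connected group of isometries preserving $\Sigma$ acts conformally on it, hence by translations. So $\dim\Gamma\geq1$ in case (N2).
\item[*] For a subgroup $G\subset\R^2$ we set $G^*=\{n\in\R^2;\ n\cdot G\subset2\pi\Z\}$. Thus $\Gamma^*\subset\Lambda^*$. The points of $\Q\Lambda^*$ are called \emph{rational}.
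\item[*] Real vectors are identified with complex numbers. On $\C^2$ we use the coordinates $a=k^1+ik^2$ and $b=k^1-ik^2$, so that $|a-\bar b|=2|\mathrm{Im}\,k|$.
\item[*] $D=\partial_1-i\partial_2$ and $\bar D=\partial_1+i\partial_2$. They act on $e^{ik\cdot x}$ as multiplication by $ib$ and $ia$.
\item[*] $\T=\R/2\pi\Z$, and $|s|_\T=\dist(s,2\pi\Z)$.
\end{itemize}

The operator $\M$ is the Euler--Lagrange operator of the area integrand
\[
J=\sqrt{\det g_u}\,\sqrt{1+|du|^2_{g_u}},
\]
whose coefficients are $\Gamma$-invariant. Since $\Sigma$ is minimal, we have up to terms of order five
\begin{equation}\label{J}
\begin{split}
J={}&e^{2\omega}+\tfrac12(|\nabla u|^2+Vu^2)+\tfrac12u\big(\mu(Du)^2+\bar\mu(\bar Du)^2\big)+f_3u^3\\
&-\tfrac18e^{-2\omega}(Du)^2(\bar Du)^2+u^2f_2(\nabla u,\nabla u)+f_4u^4 .
\end{split}
\end{equation}
The functions $f_3,f_4$ and the bilinear form $f_2$ are smooth, and their values will play no role. The quadratic part of $\M(u)$ is $\frac12N(u,u)$, where
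\begin{equation}\label{N}
N(u,u')=\mu\,Du\,Du'-D\big(\mu D(uu')\big)+\bar\mu\,\bar Du\,\bar Du'-\bar D\big(\bar\mu\bar D(uu')\big)+6f_3uu' .
\end{equation}
We denote by $N_4(u_1,u_2,u_3,u_4)$ the mean of the fourth differential of $J$ at $0$.

\subsection{Properties of the Fermi curve}

For $k\in\C^2$ let $H(k)=e^{-ik\cdot x}He^{ik\cdot x}$, acting on $\Gamma$-invariant functions. It is a Fredholm operator of index zero, and its transpose is $H(-k)$.

\begin{definition}
The \textbf{Fermi curve} $\F\subset\C^2$ is the set of $k$ such that $H(k)$ is not invertible. We set $\F_\R=\F\cap\R^2$. A point $k\in\F$ is \textbf{regular} if the kernels of $H(\pm k)$ are lines $\C w_{\pm k}$ and if, with $\psi_{\pm k}=e^{\pm ik\cdot x}w_{\pm k}$,
\[
v(k):=-2i\av{\psi_{-k}\nabla\psi_k}\neq0 .
\]
\end{definition}

The set $\F$ is invariant under $\Gamma^*$, under $k\mapsto-k$ and under $k\mapsto\bar k$. We always count its points modulo $\Gamma^*$. Ellipticity means that $\F_\R$ is infinite, and nondegeneracy implies $0\notin\F$. At a real regular point we normalize $\av{|w_k|^2}=1$ and $w_{-k}=\overline{w_k}$. Then $v(k)$ is the gradient of the eigenvalue of $H(k)$ which vanishes at $k$, so it is real and normal to $\F_\R$.

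The next two statements are essentially contained in \cite{Kr,FKT}. We prove them in appendix A in the form that we need.

\begin{lemma}\label{asym}
Let $\delta>0$ be less than a tenth of the length of every nonzero vector of $\Lambda^*$. Assume that $\dist(\bar b,\Gamma^*)\geq\delta$ and that $|a-\bar b|$ is large.
\begin{itemize}
\item[1)] If $\dist(a,\Gamma^*)\ge\delta$, then $H(k)$ is invertible and $H(k)^{-1}=O(|a-\bar b|^{-1})$ on $L^2$.
\item[2)] For $|a|\le\delta$ there is a holomorphic function $d(k)=ab+\av V+O(|b|^{-1})$ whose zeros are the points of $\F$. Where $|d|$ is bounded below, we have in $L^2$
\[
H(k)^{-1}f=\av f/d(k)+O(|b|^{-1}\|f\|).
\]
\item[3)] For each $b$ the function $d$ has exactly one zero with $|a|\le\delta$. It is a regular point, $a=-\av V/b+O(|b|^{-2})$, and we can take $w_k=1+O(|b|^{-1})$ in $C^2$.
\end{itemize}
\end{lemma}

We denote by $E_+$ the set of points given by 3), and by $E_-$ its complex conjugate. The same statements hold for $E_-$ with $a$ and $b$ exchanged.

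\begin{proposition}\label{irr}
$\F/\Gamma^*$ is an irreducible analytic curve, and $\F_\R/\Gamma^*$ is compact. The nonregular points form a closed discrete set. For each nonzero $e\in\R^2$, the zeros of $e\cdot v$ are isolated in the set of regular points. In particular $\F_\R$ contains no segment.
\end{proposition}

Thus the regular points form a connected Riemann surface in $\C^2/\Gamma^*$. We will also need three arithmetic facts.

\begin{lemma}\label{aff}
Let $\rho\in\Q\setminus\{0\}$ and $n\in\R^2$, with $(\rho,n)\notin\{\pm1\}\times\Gamma^*$. Then the set $\{k\in\F;\ \rho k+n\in\F\}$ is discrete.
\end{lemma}

\begin{proof}
Write $\rho=m/m'$ in lowest terms. If the set is not discrete, the irreducible curves $m\F+m'n$ and $m'\F$ of $\C^2/\Gamma^*$ coincide. So for each $k\in E_+$ we have $\rho k+n'\in\F$, for some $n'$ in a fixed finite set of representatives of $n+\frac1{m'}\Gamma^*$ modulo $\Gamma^*$.

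If $\delta$ is small, we can let $b\to\infty$ in such a way that $\bar b$ and all the $\rho\bar b+n'$ stay at distance more than $\delta$ from $\Gamma^*$, because the excluded set has density $O(\delta^2)$. By Lemma \ref{asym}, $\rho k+n'$ then lies in $E_++\Gamma^*$. Since $a\to0$ on $E_+$, this forces $n'\in\Gamma^*$. Since $ab\to-\av V\ne0$ on $E_+$, it then forces $\rho^2=1$. Hence $|m'|=1$ and $n\in\Gamma^*$.
\end{proof}

For a pair $(k_1,k_2)$ and $\rho\in\R^2$ we write $\rho k=\rho_1k_1+\rho_2k_2$ and $|\rho|=|\rho_1|+|\rho_2|$. We denote by $\eps_1,\eps_2$ the canonical basis of $\Z^2$. A pair of real regular points is \textbf{generic} if the relation
\[
\rho k+n\in\F,\qquad \rho\in\Q^2\setminus\{0\},\quad n\in\Q\Lambda^*,
\]
holds only when $\rho=\pm\eps_j$ and $n\in\Gamma^*$.

\begin{lemma}\label{gen}
Generic pairs are dense among the pairs of real regular points. For a generic pair, $\rho k$ is not rational for any $\rho\in\Q^2\setminus\{0\}$.
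\end{lemma}

\begin{proof}
By Baire's theorem it suffices to see that each forbidden relation holds on a nowhere dense set. If $\rho_1\rho_2=0$ this is Lemma \ref{aff}. Otherwise $(k_1,k_2)\mapsto\rho k$ is a local diffeomorphism on the dense open set where the two tangents are not parallel, and $\F_\R$ is nowhere dense in $\R^2$. Finally, if $\rho k+n=0$ with $n$ rational, then $k_1+m(\rho k+n)\in\F$ for all integers $m$, so the pair is not generic.
\end{proof}

\begin{lemma}\label{rat}
Given finitely many rational points $l\in\F_\R$, there is $\gamma_*\in\Gamma\cap\Q\Lambda$ such that $l\cdot\gamma_*\notin2\pi\Z$ for all of them.
\end{lemma}

\begin{proof}
In case (N1), $\F_\R$ has no rational point. In case (N2) we use that $l\notin\Gamma^*$. If $\Gamma=\R^2$, a small vector of $\Q\Lambda$ which is orthogonal to no $l$ will do. Otherwise $\Gamma=\R\gamma_0\oplus\Z\gamma_1$ with $\gamma_0,\gamma_1\in\Q\Lambda$, and each $l$ satisfies $l\cdot\gamma_0\ne0$ or $l\cdot\gamma_1\notin2\pi\Z$. We take $\gamma_*=\gamma_1+s\gamma_0$ with $s\ne0$ small and rational.
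\end{proof}

\section{The interaction of two Bloch waves}

Let $\Omega$ be the set of pairs $(k,k')$ of regular points such that $k\pm k'\notin\F$. On a function $e^{ip\cdot x}f$, with $f$ invariant under $\Gamma$ and $p\notin\F$, we define $H^{-1}$ by means of $H(p)^{-1}$. On $\Omega$ we set
\begin{align*}
X_0(k,k')&=\av{N(\psi_k,\psi_{-k})\,H^{-1}N(\psi_{k'},\psi_{-k'})},\\
X(k,k')&=\av{N(\psi_{-k},\psi_{-k'})\,H^{-1}N(\psi_k,\psi_{k'})},\\
\beta(k,k')&=N_4(\psi_k,\psi_{-k},\psi_{k'},\psi_{-k'})-X_0(k,k')-X(k,k')-X(k,-k').
\end{align*}
The function $\beta$ is symmetric. It is holomorphic for local holomorphic choices of the $w_k$, and another choice multiplies it by a nonzero factor. When its entries are defined, the \textbf{twist matrix} is
\[
B(k_1,k_2)=\begin{pmatrix}\frac12\beta(k_1,k_1)&\beta(k_1,k_2)\\ \beta(k_1,k_2)&\frac12\beta(k_2,k_2)\end{pmatrix}.
\]

\begin{lemma}\label{inf}
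Let $\bar b=n+2\delta$ with $n\in\Lambda^*$ large. Let $k,k'\in E_+$ have second coordinates $b$ and $2b$, and let $k''=\overline{k'}\in E_-$. Then $(k,k)$, $(k,k')$ and $(k,k'')$ belong to $\Omega$, and up to errors $O(|b|^3)$
\begin{align}
\beta(k,k)&=b^4\Big(3\frac{\av\mu^2}{\av V}-2\av{\mu H^{-1}\mu}\Big),\label{b1}\\
\beta(k,k')&=4b^4\Big(2\frac{\av\mu^2}{\av V}-\av{\mu H^{-1}\mu}\Big),\label{b2}\\
\beta(k,k'')&=-4|b|^4\Big(\tfrac12\av{e^{-2\omega}}+\av{\bar\mu H^{-1}\mu}\Big).\label{b3}
\end{align}
\end{lemma}

\begin{proof}
The points $\bar b,2\bar b,3\bar b$ are at distance at least $2\delta$ from $\Lambda^*$, so Lemma \ref{asym} applies to all the nonzero points which occur below. Let $k_1,k_2$ be among $\pm k,\pm k',\pm k''$, with coordinates $(a_j,b_j)$. Since $w_{k_j}=1+O(|b|^{-1})$ in $C^2$, formula \eqref{N} gives
\begin{equation}\label{src}
e^{-i(k_1+k_2)\cdot x}N(\psi_{k_1},\psi_{k_2})=(b_1^2+b_1b_2+b_2^2)\mu+(a_1^2+a_1a_2+a_2^2)\bar\mu+O(|b|).
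\end{equation}

We begin with \eqref{b3}. The first coordinate of $k''$ is $2\bar b$. In $N_4$, the only contribution of order $|b|^4$ comes from the term $-\frac18e^{-2\omega}(Du)^2(\bar Du)^2$, with $D$ falling on $\psi_{\pm k}$ and $\bar D$ on $\psi_{\pm k''}$. This happens in four ways, so the contribution is $-\frac12b^2(2\bar b)^2\av{e^{-2\omega}}$. By \eqref{src},
\[
X_0(k,k'')=b^2(2\bar b)^2\av{\mu H^{-1}\bar\mu}+O(|b|^3).
\]
Finally $H(k\pm k'')^{-1}=O(|b|^{-1})$ by point 1) of Lemma \ref{asym}, so $X(k,\pm k'')=O(|b|^3)$. This proves \eqref{b3}.

Now let $k_2\in E_+$ have second coordinate $b_2\in\{b,2b,-2b\}$, and set $p=b^2+bb_2+b_2^2$. Then $N_4=O(|b|^2)$ and $X_0(k,k_2)=b^2b_2^2\av{\mu H^{-1}\mu}+O(|b|^3)$. By points 2) and 3) of Lemma \ref{asym},
\[
d(k+k_2)=\av V-\av V\frac{(b+b_2)^2}{bb_2}+O(|b|^{-1})=-\av V\frac p{bb_2}+O(|b|^{-1}),
\]
which tends to a nonzero constant. Hence $k+k_2\notin\F$ and
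\[
X(k,k_2)=-p\,b\,b_2\frac{\av\mu^2}{\av V}+O(|b|^3).
\]
The three values of $pbb_2$ are $3b^4$, $14b^4$ and $-6b^4$. The last two give \eqref{b2}. The first gives \eqref{b1}, because $X(k,-k)=X_0(k,k)$.
\end{proof}

\begin{proposition}\label{twist}
$B$ is defined and invertible on a dense open set of pairs of real regular points.
\end{proposition}

\begin{proof}
If $\beta$ vanished identically, \eqref{b1}, \eqref{b2} and \eqref{b3} would give the three identities \eqref{exc}. So $\beta\not\equiv0$.

The pairs of regular points form a connected complex surface, and $B$ is defined outside a proper analytic subset of it. Suppose that $\det B\equiv0$. On the diagonal $\det B=-\frac34\beta(k,k)^2$, so $\beta(k,k)\equiv0$. Then $\det B=-\beta(k_1,k_2)^2$, so $\beta\equiv0$, which is a contradiction. Finally, the real pairs form a totally real surface, and a nonzero holomorphic function cannot vanish on an open subset of it.
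\end{proof}

\section{Approximate solutions and their linearization}

\subsection{Solutions up to high order}

We fix $K=100$.

\begin{definition}
A triple $(k_1,k_2,e)$, made of two real regular points and a unit vector of $\R^2$, is \textbf{admissible} if
\begin{itemize}
\item[(A1)] for $m\in\Z^2$, we have $mk\notin\F$ when $|m|\le K+1$ and $m\ne\pm\eps_1,\pm\eps_2$, and $mk\notin\Lambda^*$ when $0<|m|\le K$;
\item[(A2)] $\det B(k_1,k_2)\neq0$;
\item[(A3)] $v_j:=e\cdot v(k_j)\ne0$ for $j=1,2$;
\item[(A4)] no line through $0$ contained in $\Gamma$ is orthogonal to both $k_1$ and $k_2$.
\end{itemize}
\end{definition}

These conditions are open. By Lemma \ref{gen} and Propositions \ref{irr} and \ref{twist}, they are also dense.

We work with functions $U(x,\theta)$ on $(\R^2/\Gamma)\times\T^2$, and $(U,U')$ is the mean of $U\overline{U'}$. For $\kappa=(\kappa_1,\kappa_2)\in(\R^2)^2$, let $\M_\kappa$ be obtained from $\M$ by replacing $\nabla$ with
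\[
\nabla_\kappa=\nabla_x+\kappa_1\partial_{\theta_1}+\kappa_2\partial_{\theta_2}.
\]
This is the way $\M$ acts on $U(x,\kappa_1\cdot x+\theta_1,\kappa_2\cdot x+\theta_2)$. We set $z_j=r_je^{i\theta_j}$, $I=(r_1^2,r_2^2)$, $r=|(r_1,r_2)|$ and $w_j=w_{k_j}$. By a polynomial in $z$ we mean a polynomial in the $z_j$ and $\bar z_j$ whose coefficients are smooth functions on $\R^2/\Gamma$. Errors are measured in any $C^n$ norm.

\begin{lemma}\label{app}
Given an admissible triple, there are a real-valued polynomial $U$ in $z$ and a polynomial map $\sigma:\R^2\to\R^2$ with $\sigma(0)=0$ such that, for $\kappa_j=k_j+\sigma_j(I)e$,
\begin{equation}\label{err}
\M_\kappa(U)=O(r^{K+1}).
\end{equation}
Moreover $U=2\,\mathrm{Re}(z_1w_1+z_2w_2)+O(r^2)$, $(U,w_je^{i\theta_j})=r_j$, and
\[
d\sigma(0)=-\mathrm{diag}(v_1,v_2)^{-1}B .
\]
\end{lemma}

\begin{proof}
We remove the error degree by degree. A monomial with angular part $e^{im\cdot\theta}$, $m\ne\pm\eps_j$, is removed by inverting $H(mk)$. The remaining terms of lowest degree have the form $z_jI^\alpha R_{j\alpha}(x)$, or are the conjugates of such terms.

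The mean of $\M_\kappa(U)\partial_{\theta_j}U$ is zero, because it is the mean of the derivative of $J$ in $\theta_j$. The part of lowest degree of this identity says that each $\av{R_{j\alpha}\bar w_j}$ is real. Adding $cI^\alpha$ to $\sigma_j$ adds $cv_j$ to this number, so a real $c$ cancels it. We then invert $H(k_j)$ on the orthogonal complement of $w_j$.

If $U_1$ is the linear part of $U$, the quadratic part is $-\frac12H^{-1}N(U_1,U_1)$. Substituting it, we find that the coefficients of $z_1I_1$ and $z_1I_2$ in the cubic error have components $\frac12\beta(k_1,k_1)$ and $\beta(k_1,k_2)$ along $w_1$. The same holds with the indices exchanged, and this gives $d\sigma(0)$.
\end{proof}

In particular $\sigma$ is a local diffeomorphism at $0$.

\subsection{The reduced linear operator}

Let $\LL(q)$ be the linearization of $\M_\kappa$ at $U$, with $\nabla_\kappa$ replaced by $\nabla_\kappa+iq$. It is symmetric for real $q$. For $r=0$ it acts as $H(q+mk)$ on the Fourier mode $e^{im\cdot\theta}$.

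A point $l\in\F$ is \textbf{resonant} if $l+mk\in\F$ for some $m\in\Z^2$ with $0<|m|\le K$. The resonant points form a closed discrete set, by (A1) and Lemma \ref{aff}. They include $\pm k_1,\pm k_2$. We consider two situations:
\begin{itemize}
\item[(a)] $l\in\F_\R$ is regular and not resonant, and $S=\{0\}$;
\item[(b)] $l=0$ and $S=\{\pm\eps_1,\pm\eps_2\}$.
\end{itemize}
For $m\in S$ we set $W_m=w_{l+mk}e^{im\cdot\theta}$.

\begin{lemma}\label{red}
In both situations there are functions $\Phi_m$, $m\in S$, and a matrix $T=(T_{m'm})$, holomorphic in $q$ near $l$ and polynomial of degree at most $K$ in $(r_1,r_2)$, such that
\begin{equation}\label{gru}
\LL(q)\Phi_m=\sum_{m'\in S}T_{m'm}W_{m'}+O(r^{K+1}),\qquad(\Phi_m,W_{m'})=\delta_{mm'} .
\end{equation}
We have $\Phi_m=W_m$ when $q=l$ and $r=0$. The matrix $T$ is Hermitian for real $q$. For $r=0$ it is diagonal, with entries $v(l+mk)\cdot(q-l)+O(|q-l|^2)$. In situation (a), $T=T(q,I)$ depends on $r_1,r_2$ only through $I$, and $\partial_{I_j}T(l,0)=\beta(l,k_j)$.
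\end{lemma}

\begin{proof}
We solve \eqref{gru} degree by degree. The term of degree $n$ of $\LL(q)$ shifts the Fourier modes by at most $n$, so only modes within distance $K$ of $S$ occur. On such a mode $m\notin S$, the operator $H(q+mk)$ is invertible for $q$ near $l$. On a mode $m\in S$, the map $(f,c)\mapsto H(q+mk)f-cw_{l+mk}$ is invertible on the pairs with $f\perp w_{l+mk}$. This gives $\Phi_m$ and $T$, and their form for $r=0$.

By \eqref{gru}, $T_{m'm}=(\LL(q)\Phi_m,\Phi_{m'})+O(r^{K+1})$, so $T$ is Hermitian. In situation (a), $\Phi_0$ is a polynomial in $z$, so $T$ is a polynomial in $I$. The coefficient of $z_j\bar z_j$ in the second step of the recursion has component $\beta(l,k_j)$ along $w_l$, by the definition of $\beta$.
\end{proof}

We say that $l$ is \textbf{good} if it is regular and not resonant, and $e\cdot v(l)\ne0$. For a real good point, the equation $T(l+se,I)=0$ has a unique small solution $s=s_l(I)$, which is real and analytic. We define $\alpha_l\in\R^2$ and a quadratic form $Q_l$ by
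\begin{equation}\label{sl}
s_l(\sigma^{-1}(y))=\alpha_l\cdot y+Q_l(y)+O(|y|^3).
\end{equation}

The Taylor polynomial of degree two of $s_l$ can be described without $T$. It is the unique polynomial $s(I)$ of degree at most two, with $s(0)=0$, for which
\begin{equation}\label{char}
\LL(l+s(I)e)\Phi=O(r^5)
\end{equation}
has a solution $\Phi$ which is polynomial in $z$ and nonzero at $z=0$. Indeed, at each degree the modes $m\ne0$ are determined. The solvability condition on the mode $0$ determines the next coefficients of $s$, because $e\cdot v(l)\ne0$. The only freedom left is to multiply $\Phi$ by a polynomial in $I$. This recursion also makes sense for complex $l$. Hence $Q_l$ extends holomorphically to the set of all good points, which is connected by Proposition \ref{irr}.

\begin{lemma}\label{Q}
There is a nonempty open set $\OO$ of admissible triples for which the zeros of $l\mapsto Q_l$ are isolated in the set of good points.
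\end{lemma}

\begin{proof}
Fix $k_1,k_2$ satisfying (A1), (A2) and (A4). The function $\beta(\cdot,k_1)$ is not identically zero, since $B$ is invertible. Hence there is a real, regular, nonresonant point $l_0$ such that $\beta(l_0,k_1)\ne0$, the curvature of $\F_\R$ at $l_0$ is not zero, and the unit tangent $e$ at $l_0$ satisfies (A3). For all nearby triples there is a nearby point $l_0$ with the same properties, at which the tangent is the new $e$. We take these triples for $\OO$.

Let $T$ be the function of Lemma \ref{red} at $l_0$. Since $T(\cdot,0)$ is a defining function of $\F_\R$, we have at $(l_0,0)$
\[
\partial_eT=0,\qquad\partial_e^2T\ne0,\qquad\partial_{I_1}T\ne0 .
\]
The points $l\ne l_0$ of $\F_\R$ near $l_0$ are good, and by \eqref{char} we can compute $Q_l$ with this function $T$. Let $\xi=d\sigma(0)\eps_1$. Differentiating twice the equation $T(l+se,\sigma^{-1}(y))=0$ in the direction $\xi$, we find
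\[
2Q_l(\xi)=-\frac{\partial_e^2T\,(\partial_{I_1}T)^2}{(\partial_eT)^3}+O\big(|\partial_eT|^{-2}\big),
\]
with all derivatives taken at $(l,0)$. This is unbounded as $l\to l_0$. So the holomorphic map $l\mapsto Q_l$ is not identically zero.
\end{proof}

\begin{lemma}\label{cell}
After replacing $\OO$ by a smaller product of open arcs, each of the following three subsets of $\F_\R$ consists of a fixed finite number of points, which are Lipschitz functions of the triple in $\OO$:
\begin{itemize}
\item[1)] the resonant points, which depend only on $k_1,k_2$;
\item[2)] the regular points with $e\cdot v(l)=0$, which depend only on $e$;
\item[3)] the good points with $Q_l=0$.
\end{itemize}
Moreover $\alpha_l$ is bounded on the third set, uniformly on $\OO$.
\end{lemma}

This follows from the cell decomposition of subanalytic sets (see appendix B).

\section{The choice of the covering}

We first choose one period $\gamma$, which then stays fixed. For a real good point $l$ we define a homomorphism $\chi_l:\Lambda\times\Z^2\to\T$ by
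\[
\chi_l(\eta,p)=(l-\alpha_lk)\cdot\eta+2\pi\,\alpha_l\cdot p .
\]

\begin{proposition}\label{cyl}
There are an admissible triple and a nonzero $\gamma\in\Gamma\cap\Q\Lambda$ such that:
\begin{itemize}
\item[1)] $e\cdot\gamma=0$, and $k_j\cdot\gamma\in2\pi\Z$ for $j=1,2$;
\item[2)] the set $\mathcal E=\{l\in\F_\R;\ l\cdot\gamma\in2\pi\Z\}\setminus\{\pm k_1,\pm k_2\}$ is finite and consists of good points;
\item[3)] for some $(\eta_0,p_0)$, we have $\chi_l(\eta_0,p_0)\ne0$ for all $l\in\mathcal E$ with $Q_l=0$.
\end{itemize}
\end{proposition}

We will use twice the following standard fact. For a homomorphism from a lattice to a torus, the preimage of an open set is either empty or \emph{relatively dense}, which means that it meets every ball of some fixed radius.

\begin{proof}
\textbf{Step 1:} The points to be avoided.

Fix $(k_1^\circ,k_2^\circ,e^\circ)\in\OO$ with $(k_1^\circ,k_2^\circ)$ generic. Let $n_0$ be the number of points in the third set of Lemma \ref{cell}, and let $\mathcal P$ be the finite set $\F_\R\cap\frac1{n_0!}\Lambda^*$. We claim that for triples close to the fixed one,
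\begin{equation}\label{ord}
l\text{ good},\quad Q_l=0,\quad l\notin\mathcal P\quad\Longrightarrow\quad\chi_l\text{ has order greater than }n_0 .
\end{equation}
If the order is at most $n_0$, then $l=\rho k+n$ with $\rho=\alpha_l\in\frac1{n_0!}\Z^2$ and $n\in\frac1{n_0!}\Lambda^*$. Since $\alpha_l$ is bounded and $l$ can be taken in a bounded set, only finitely many pairs $(\rho,n)$ can occur. We have $\rho\ne0$ because $l\notin\mathcal P$, and $(\rho,n)\notin\{\pm\eps_j\}\times\Gamma^*$ because $\pm k_j$ is not good. For the remaining pairs $\rho k^\circ+n\notin\F$, and this persists for nearby triples. This proves \eqref{ord}.

Let $Z$ be the union of $\mathcal P$, of the real nonregular points, and of the first two sets of Lemma \ref{cell} for the fixed triple, with the points $\pm k_j^\circ$ removed. It is a finite set. By genericity, each $l\in Z$ is either rational or has no nonzero multiple in $\Z k_1^\circ+\Z k_2^\circ+\Lambda^*$. Let $Z'$ be the set of points of the second kind.\\

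\textbf{Step 2:} The choice of $\gamma$.

Let $\gamma_*$ be given by Lemma \ref{rat} for the rational points of $Z$. Let $n_1\geq1$ be an integer such that $n_1l\in\Lambda^*$ for these points. Let $G$ be the closure of the image of $n_1\Lambda$ under the map
\[
\gamma\mapsto\big(k_1^\circ\cdot\gamma,\ k_2^\circ\cdot\gamma,\ (l\cdot\gamma)_{l\in Z'}\big)\in\T^2\times\T^{Z'} .
\]
By Lemma \ref{gen} and Kronecker's theorem, $G$ projects onto $\T^2$. Each coordinate $l\in Z'$ takes infinitely many values on the kernel of this projection. Otherwise a multiple of it would factor through $\T^2$, and a multiple of $l$ would lie in $\Z k_1^\circ+\Z k_2^\circ+\Lambda^*$. So on any coset of the kernel, these coordinates are nonzero almost everywhere for the Haar measure.

It follows that the closure of the image of $\gamma_*+n_1\Lambda$ contains a point whose first two coordinates are zero and whose other coordinates are not. Hence there is $c>0$ such that, for every $\eps>0$, the set of $\gamma\in\gamma_*+n_1\Lambda$ with
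\[
|k_j^\circ\cdot\gamma|_\T<\eps\quad(j=1,2),\qquad|l\cdot\gamma|_\T>c\quad(l\in Z)
\]
is relatively dense. We fix a small $\eps$. We then take such a $\gamma$, very large and within a distance $C_\eps$ of the line orthogonal to $e^\circ$.\\

\textbf{Step 3:} The adjustment of the triple.

Let $e$ be the unit vector orthogonal to $\gamma$ with $|e-e^\circ|\le C_\eps/|\gamma|$. By (A3), the derivative of $k\mapsto k\cdot\gamma$ along $\F_\R$ near $k_j^\circ$ is of order $|\gamma|$. So there is $k_j\in\F_\R$ with $k_j\cdot\gamma\in2\pi\Z$ and $|k_j-k_j^\circ|\le C\eps/|\gamma|$, where $C$ does not depend on $\eps$. This gives 1).

We check that $\mathcal E$ contains only good points outside $\mathcal P$. The nonregular points and the points of $\mathcal P$ have not moved. A resonant point $l\ne\pm k_j$ is within $C\eps/|\gamma|$ of a point of $Z$, so $|l\cdot\gamma|_\T>c-C\eps>0$. A regular point $l$ with tangent $e$ is within $C_\eps/|\gamma|$ of a regular point $l^\circ\in Z$. Since $e\cdot\gamma=0$,
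\[
|(l-l^\circ)\cdot\gamma|\le C|\gamma|\,|l-l^\circ|^2\le C_\eps/|\gamma|<c .
\]
So none of these points lies in $\mathcal E$. The lines $\{l\cdot\gamma\in2\pi\Z\}$ thus meet $\F_\R$ transversally at regular points, and 2) follows by compactness.

Finally, by \eqref{ord}, point 3) involves at most $n_0$ homomorphisms, whose kernels have density at most $1/(n_0+1)$. These kernels cannot cover $\Lambda\times\Z^2$.
\end{proof}

From now on the triple and $\gamma$ are fixed, and the constants $c,C>0$ may depend on them. We now choose the second period.

\begin{proposition}\label{per}
There are sequences of $\eta\in\Lambda$ and of amplitudes $(r_1,r_2)\to0$ such that, with $\tau=e\cdot\eta$ and $\Lambda_\eta=\Z\gamma+\Z\eta$:
\begin{itemize}
\item[1)] $r_1,r_2\geq cr$ and $cr^{-4}\le\tau\le Cr^{-4}$;
\item[2)] $\kappa_1,\kappa_2\in\Lambda_\eta^*$;
\item[3)] $|l\cdot\eta+\tau s_l(I)|_\T\ge c$ for all $l\in\mathcal E$.
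\end{itemize}
\end{proposition}

\begin{proof}
By point 3) of Proposition \ref{cyl}, we can choose $\xi$ in the image of the open positive quadrant under $d\sigma(0)$ such that
\[
|\chi_l(\eta_0,p_0)+Q_l(\xi)|_\T\geq3c>0\quad\text{for all }l\in\mathcal E .
\]
The set of $(\eta,p)$ with $|\chi_l(\eta,p)-\chi_l(\eta_0,p_0)|_\T<c$ for all $l\in\mathcal E$ is relatively dense in $\R^4$. Set $\zeta_j=2\pi p_j-k_j\cdot\eta$. For each large $\lambda$ we can therefore pick $(\eta,p)$ in this set with
\[
\eta=\lambda e+O(1),\qquad\zeta=\sqrt\lambda\,\xi+O(1).
\]
We define $I$ by $\sigma(I)=\zeta/\tau$. Both components of $I$ are positive and of order $\lambda^{-1/2}$, which gives 1). We have $\kappa_j\cdot\gamma=k_j\cdot\gamma$ and $\kappa_j\cdot\eta=2\pi p_j$, which gives 2). By \eqref{sl},
\[
l\cdot\eta+\tau s_l(I)=l\cdot\eta+\alpha_l\cdot\zeta+\frac{Q_l(\zeta)}\tau+O\Big(\frac{|\zeta|^3}{\tau^2}\Big)=\chi_l(\eta,p)+Q_l(\xi)+o(1),
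\]
which gives 3).
\end{proof}

\section{Minimal tori near an elliptic minimal torus}

In this section we prove Theorem \ref{main}. We take a term of the sequence of Proposition \ref{per} with $r$ small. For $\theta\in\T^2$, $q\in\Lambda_\eta^*$ and a function $\Phi$ on $(\R^2/\Gamma)\times\T^2$, we set
\[
[\Phi]_q(x)=e^{iq\cdot x}\Phi(x,\kappa_1\cdot x+\theta_1,\kappa_2\cdot x+\theta_2).
\]
This function is $\Lambda_\eta$-periodic. Let $u_\theta=[U]_0$, and let $L$ be the linearization of $\M$ at $u_\theta$. Then
\[
\M(u_\theta)=O(r^{K+1}),\qquad L[\Phi]_q=[\LL(q)\Phi]_q .
\]
We also set $h_j=\mathrm{Im}\,[w_je^{i\theta_j}]_0$, so that $\partial_{\theta_j}u_\theta=-2r_jh_j+O(r^2)$. On $\R^2/\Lambda_\eta$, the product $(\cdot,\cdot)$ and the Sobolev norms are defined with the mean, and $\|\cdot\|$ is the $L^2$ norm. We have $(h_j,h_{j'})=\frac12\delta_{jj'}$. All estimates below are uniform in $\theta$, and $s_0>0$ is a small constant independent of $r$.\\

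\textbf{Step 1:} The matrix $T$ in situation (b).

We write $T(s)$ and $\LL(s)$ for the values at $q=se$, and $\LL'$ for the derivative in $s$ at $0$. For a function $\Phi$ let $\pi\Phi=((\Phi,W_m))_{m\in S}\in\C^4$. Let $f_j^\pm\in\C^4$ have entry $1$ at $\eps_j$, entry $\pm1$ at $-\eps_j$, and entries $0$ elsewhere. We claim that
\begin{align}
\|T(s)^{-1}\|&\le Cr^{-16}&&\text{for real $s$ with }2\pi/\tau\le|s|\le s_0,\label{T1}\\
|T(0)f|&\ge cr^2|f|&&\text{for }f\in\mathrm{span}(f_1^+,f_2^+).\label{T2}
\end{align}

By \eqref{gru} and the symmetry of $\LL(s)$, we have for real $s$
\begin{equation}\label{dual}
T(s)\pi\Phi=\big((\LL(s)\Phi,\Phi_m)\big)_{m\in S}+O(r^{K+1}\|\Phi\|).
\end{equation}
Regard $r_1,r_2$ as functions of $y=\sigma(I)$, and set $X_j=\partial_{\theta_j}U=O(r)$ and $Y_j=\partial_{y_j}U=O(r^{-1})$. By the normalization in Lemma \ref{app}, $\pi X_j=ir_jf_j^-$, and $\pi Y_1,\pi Y_2$ form a basis of $\mathrm{span}(f_1^+,f_2^+)$.

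Differentiating $\nabla_\kappa$ in $y_j$ gives $e\,\partial_{\theta_j}$, while differentiating $\nabla_\kappa+ise$ in $s$ gives $ie$. So the derivative of $\M_\kappa(U)$ in $y_j$, with $U$ kept fixed, is $-i\LL'X_j$. The error \eqref{err} is a smooth function of $(x,z)$, so we can differentiate it. We get
\[
\LL(0)X_j=O(r^{K+1}),\qquad\LL(0)Y_j=i\LL'X_j+O(r^{K-1}).
\]
With \eqref{dual}, the second identity gives $T(0)\pi Y_j=-r_jv_jf_j^++O(r^2)$. Since $|\pi Y_j|\le C/r$, this proves \eqref{T2}.

The two identities also give $\LL(s)(X_j+isY_j)=O(s^2r^{-1}+r^{K-1})$. By \eqref{dual}, the same bound holds for $T(s)\pi(X_j+isY_j)$. The two vectors $\pi(X_j+isY_j)$ form with $f_1^+,f_2^+$ a basis whose determinant has modulus $4r_1r_2$. Hence
\begin{equation}\label{det}
|\det T(s)|\le Cr^{-4}(s^4+r^{2K}).
\end{equation}
For $r=0$ we have $\det T(s)=v_1^2v_2^2s^4+O(s^5)$. By the Weierstrass preparation theorem, for $|s|\le s_0$ the function $\det T(s)$ is the product of a polynomial $s^4+p_3s^3+\dots+p_0$ and a factor whose modulus is bounded above and below. We apply \eqref{det} on the interval $|s|\le r^{50}$ and find $|p_j|\le Cr^{196-50j}\le Cr^{46}$. For $|s|\ge2\pi/\tau\ge cr^4$ we deduce $|\det T(s)|\ge cr^{16}$. This proves \eqref{T1}.\\

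\textbf{Step 2:} An a priori estimate.

We claim that every real $\Lambda_\eta$-periodic function $\varphi$ orthogonal to $h_1$ and $h_2$ satisfies
\begin{equation}\label{apr}
\|\varphi\|_{H^2}\le Cr^{-18}\|L\varphi\| .
\end{equation}
Write $\varphi=\sum e^{iq\cdot x}\varphi_q$, where $q$ runs over $\Lambda_\eta^*/\Gamma^*$ and $\varphi_q$ is $\Gamma$-invariant. We call $q$ \emph{critical} if it has the form $l+se$ with $l\in\mathcal E$, or the form $\pm\kappa_j+se$, with $|s|\le s_0$. There are at most $C\tau$ critical points.

Every $q$ satisfies $q\cdot\gamma\in2\pi\Z$. So the noncritical points stay at a fixed distance from $\F_\R$, and for them $\|\varphi_q\|\le C\|H(q)\varphi_q\|$. For a critical $q$ we have
\[
\|\varphi_q\|\le C(\|H(q)\varphi_q\|+|a_q|),
\]
where $a_q$ is the component of $\varphi_q$ along $w_l$ or $w_{\pm k_j}$. We also have $\|(L-H)\varphi\|\le Cr\|\varphi\|_{H^2}$. Hence
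\begin{equation}\label{coer}
\|\varphi\|_{H^2}\le C\|L\varphi\|+C\tau^{1/2}\max|a_q| .
\end{equation}

Pairing $L\varphi$ with $[\Phi_m]_q$ and using \eqref{gru}, we obtain
\begin{equation}\label{pair}
T(q)\big((\varphi,[W_m]_q)\big)_{m\in S}=O(\|L\varphi\|+r^{K+1}\|\varphi\|).
\end{equation}
The entry $(\varphi,[W_m]_q)$ is $a_{q+m\kappa}$, up to a factor of modulus one. There are three cases.
\begin{itemize}
\item[*] In situation (a) with $q=l+se$, we have $l\cdot\eta+s\tau\in2\pi\Z$. By point 3) of Proposition \ref{per}, $|T(q,I)|\ge c|s-s_l(I)|\ge c/\tau$.
\item[*] In situation (b) with $q=se\ne0$, we have $|s|\ge2\pi/\tau$, and \eqref{T1} applies.
\item[*] In situation (b) with $q=0$, the vector in \eqref{pair} lies in $\mathrm{span}(f_1^+,f_2^+)$, because $\varphi$ is real and orthogonal to $h_1,h_2$. So \eqref{T2} applies.
\end{itemize}
Therefore $\max|a_q|\le Cr^{-16}(\|L\varphi\|+r^{K+1}\|\varphi\|)$. Since $\tau^{1/2}\le Cr^{-2}$, estimate \eqref{apr} follows from \eqref{coer}.\\

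\textbf{Step 3:} The equation modulo $h_1,h_2$.

Consider the linear problem
\[
L\varphi=f+c_1h_1+c_2h_2,\qquad(\varphi,h_1)=(\varphi,h_2)=0 .
\]
We pair it with $\partial_{\theta_j}u_\theta/r_j$, whose image under $L$ is $O(r^K)$. This gives $|c_j|\le C(\|f\|+r^K\|\varphi\|)$. By \eqref{apr}, $\|\varphi\|\le Cr^{-18}\|f\|$. The problem is Fredholm of index zero, so it is uniquely solvable. The $L^2$ norm of $\varphi$ on a unit disc is at most $C\tau^{1/2}\|\varphi\|$, and the Schauder estimates give
\[
\|\varphi\|_{C^{2,1/2}}\le Cr^{-20}\|f\|_{C^{0,1/2}} .
\]

Now $\M(u_\theta)=O(r^{101})$. The remainder $\M(u_\theta+\varphi)-\M(u_\theta)-L\varphi$ satisfies the usual quadratic bounds from $C^{2,1/2}$ to $C^{0,1/2}$, with constants independent of the lattice. By the contraction principle, there is a unique $\varphi_\theta$ orthogonal to $h_1,h_2$, with $\|\varphi_\theta\|_{C^{2,1/2}}\le r^{80}$, such that
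\[
\M(u_\theta+\varphi_\theta)=c_1(\theta)h_1+c_2(\theta)h_2 .
\]
By the implicit function theorem it is of class $C^1$ in $\theta\in\T^2$.\\

\textbf{Step 4:} The choice of the phases.

Let $\theta$ maximize the area of the graph of $u_\theta+\varphi_\theta$ over a fundamental domain of $\Lambda_\eta$. Then
\[
\sum_jc_j(\theta)\big(h_j,\partial_{\theta_{j'}}u_\theta+\partial_{\theta_{j'}}\varphi_\theta\big)=0\qquad(j'=1,2).
\]
We have $(h_j,\partial_{\theta_{j'}}\varphi_\theta)=-(\partial_{\theta_{j'}}h_j,\varphi_\theta)=O(r^{80})$. So the matrix of this system is $-\mathrm{diag}(r_1,r_2)+O(r^2)$, and $c_1=c_2=0$.

Thus $u=u_\theta+\varphi_\theta$ solves \eqref{eq}. It is periodic under $\Lambda\cap\Lambda_\eta$, which has finite index in $\Lambda$ because $\gamma\in\Q\Lambda$. Along the sequence, $u\to0$ in $C^{2,1/2}$, and hence with all derivatives. The largest distance from a point of the graph to $\Sigma$ is $\max|u|$, which is of order $r$. So along a subsequence the images are pairwise distinct.\\

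\textbf{Step 5:} The tori have no continuous symmetry.

Suppose that along a subsequence each graph is tangent to a Killing field $Y$, of norm one in the finite-dimensional space of Killing fields. Write $Y=Y'+Y''$, where $Y'$ is tangent to $\Sigma$ and $Y''$ lies in a fixed complement of the subspace of such fields.

In the coordinates $(x,t)$, the field $Y'$ is a constant vector $\xi\in\R^2$ with $\R\xi\subset\Gamma$. The maps $Y'\mapsto\xi$ and $Y''\mapsto Y''\cdot\nu$ are injective. The tangency condition reads
\[
\xi\cdot\nabla u=Y''\cdot\nu+O(r|Y''|).
\]
Hence $|Y''|\le Cr$. We divide by $r$ and pass to the limit along a subsequence. We obtain $\xi\ne0$ with $\R\xi\subset\Gamma$, and nonzero complex numbers $t_1,t_2$, such that
\[
\xi\cdot\nabla\,\mathrm{Re}(t_1\psi_{k_1}+t_2\psi_{k_2})=\mathrm{Re}\sum_ji(\xi\cdot k_j)t_j\psi_{k_j}
\]
is $\Lambda$-periodic. By (A1), the four functions $\psi_{\pm k_j}$ are linearly independent, and $\Lambda$ acts on each of them by a nontrivial character. So $\xi\cdot k_1=\xi\cdot k_2=0$, which contradicts (A4). After discarding finitely many terms of the sequence, \textbf{Theorem \ref{main}} is proved. \qed

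\section{Self-shrinking tori and minimal tori in the three-sphere}

\begin{proof}[Proof of Proposition \ref{crit}]
Here $\av V<0$.

1) In case (N2), the lowest eigenvalue of $H(k)$ is negative at $k=0$, as the test function $1$ shows. It is positive when the real vector $k$ is far from $\Gamma^*$, and such vectors exist because $\dim\Gamma\geq1$. So $\F_\R$ disconnects $\R^2$. It is therefore uncountable, and $\Sigma$ is elliptic.

Next, let $\iota(k)$ be the number of negative eigenvalues of $H(k)$ on $\Lambda$-periodic functions. It is locally constant where this operator is invertible. So if it takes two values there, then $\Sigma$ is elliptic. The index of the covering $\R^2/\Lambda'$ is the sum of $\iota(k)$ over $k\in\Lambda'^*/\Lambda^*$, and in case (N1) all these operators are invertible. This gives the second assertion.

2) If $\av\mu\neq0$, the first identity in \eqref{exc} fails. If $\mu$ is a constant multiple of a real function, then $|\av{\mu H^{-1}\mu}|=|\av{\bar\mu H^{-1}\mu}|$, so the last two identities are incompatible. Finally, if \eqref{exc} holds, the functions $1$, $H^{-1}\mu_1$ and $H^{-1}\mu_2$ are orthogonal for the form $\av{fHf'}$. The values of this form on them are $\av V$, $-\frac14\av{e^{-2\omega}}$ and $-\frac14\av{e^{-2\omega}}$. So the index is at least three.
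\end{proof}

We will use the following observation. Suppose that $\Sigma$ satisfies (N2) and that the isometry group of $M$ is compact. The images of the tori of Theorem \ref{main} are invariant under no one-parameter group of isometries, so none of them is congruent to $\Sigma$. They converge to $\Sigma$ in the Hausdorff distance, and congruence classes are closed for this distance. Hence each class contains only finitely many of them.

\begin{proof}[Proof of Theorem \ref{shr}]
Let $\Sigma$ be Angenent's torus, seen as a minimal surface for the metric $e^{-|X|^2/4}|dX|^2$. We use two known facts.
\begin{itemize}
\item[*] $\Ric(\nu,\nu)>0$ on $\Sigma$ (N.~Kapouleas and P.~McGrath, Lemma 10.6 in the arXiv version of \cite{KM}).
\item[*] $\Sigma$ has no nonzero rotationally invariant Jacobi field (X.~Duan \cite[Corollary 12]{Du}; see also L.~Figueiredo \cite[Theorems B and C]{Fi}).
\end{itemize}
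Thus $\av V<0$ and (N2) holds. Meridians and parallels are curvature lines, and they are the coordinate lines of a conformal parametrization, so $\mu$ is real. By Proposition \ref{crit}, $\Sigma$ is elliptic and not exceptional, and Theorem \ref{main} applies.

A closed surface cannot shrink to two different points, since their difference would be everywhere tangent to it. So every Euclidean symmetry of a closed self-shrinker, and every congruence between two of them, belongs to $O(3)$. We conclude with the observation above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sph}]
1) In both cases the Clifford torus is a minimal orbit of an isometric action of $\T^2$, so $V$ and $\mu$ are constant. The quantity $|A|^2+\Ric(\nu,\nu)$ equals $8/(a^2+1)$ in $\mathbb S^3_a$ (see \cite{BP}). In a Berger sphere it equals the curvature of the base of the Hopf fibration. So $V<0$, and (N2) holds. We apply Proposition \ref{crit}, Theorem \ref{main} and the observation above.

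2) The Clifford tori of the round sphere form a compact manifold, and all their Jacobi fields are tangent to it. Hence every metric close to the round one has a minimal torus $\Sigma$ smoothly close to one of them \cite{Wh1}. For the Clifford torus we can take $\Lambda=2\pi\Z^2$, and then $V=-2$, $|\av\mu|=1$, $\iota(\frac12,\frac12)=4$ and $\iota(\frac12,0)=6$. The operator $H(k)$ is invertible at these two points. By continuity $\Sigma$ is elliptic, with $\av V<0$ and $\av\mu\ne0$. It satisfies (N1) if the metric is bumpy, so Theorem \ref{main} applies.
\end{proof}

\section*{Conclusion and open problems}

We have shown that hyperbolic minimal tori are isolated together with all their coverings, and that elliptic ones are not, under the hypotheses of Theorem \ref{main}. We have not treated degenerate tori, exceptional tori, tori with $\av V=0$, or tori whose real Fermi curve is finite and nonempty.\\

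\textbf{Open problem 1:} Does Theorem \ref{main} hold for exceptional tori? Our proof only uses that $\beta\not\equiv0$, and we know no elliptic torus with $\beta\equiv0$.\\

\textbf{Open problem 2:} Does every metric of positive Ricci curvature on $\mathbb S^3$ admit infinitely many immersed minimal tori?\\

\textbf{Open problem 3:} Is there a similar theorem in genus at least two?

\section*{Appendix A: On the Fermi curve}

\begin{proof}[Proof of Lemma \ref{asym}]
On $e^{in\cdot x}$, $n\in\Gamma^*$, the operator $H(k)-V$ is the multiplication by $(a+n)(b+\bar n)$. One of the numbers $|a+n|$ and $|\bar b+n|$ is at least $|a-\bar b|/2$. In case 1) both are at least $\delta$, and a Neumann series gives the result.

If $|a|\le\delta$, the same argument applies to the modes $n\ne0$. Let $P$ be the projection on functions of mean zero. Then $G=(PH(k)P)^{-1}P$ exists, and it is $O(|b|^{-1})$ on $L^2$ and on $H^4$. Eliminating the modes $n\neq0$ gives
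\[
d(k)=ab+\av V-\av{V\,GV},\qquad H(k)^{-1}f=Gf+\frac{\av f-\av{V\,Gf}}{d(k)}(1-GV).
\]
When $d(k)=0$, the kernel is spanned by $1-GV$. By Rouch\'e's theorem, $d$ has exactly one zero in the disc $|a|\le\delta$, and it is simple. This proves 2) and 3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{irr}]
Near any point of $\C^2$, the same elimination reduces $H(k)$ to a finite holomorphic matrix. Then $\F$ is the zero set of its determinant, and the regular points are those where the differential of the determinant is not zero. By Lemma \ref{asym}, $\F\ne\C^2$. So $\F$ is an analytic curve, and the nonregular points form an analytic subset.

The part of $\F/\Gamma^*$ where $|\mathrm{Im}\,k|\le R$ is compact, because $H(k)$ is invertible there when $\mathrm{Re}\,k$ is far from $\Gamma^*$. The manifold $\C^2/\Gamma^*$ is Stein, so it contains no compact curve. Hence $a-\bar b$ is unbounded on each irreducible component of $\F/\Gamma^*$.

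A component is connected, so it has points where $|a-\bar b|$ is arbitrarily large and $\dist(a-\bar b,\Gamma^*)>2\delta$. At such a point, by Lemma \ref{asym}, one of $a$ and $\bar b$ is at distance less than $\delta$ from $\Gamma^*$, and the other is then at distance more than $\delta$. So the component contains an open piece of $E_+$ or $E_-$. Now $E_+$ is a holomorphic graph over the connected set $\{|b|>R,\ \dist(\bar b,\Gamma^*)>\delta\}$. Thus every component contains $E_+$ or $E_-$.

Since $\F_\R$ is infinite, some component has infinitely many real points. They have a point of accumulation, so this component is equal to its conjugate. It therefore contains both $E_+$ and $E_-$, and it is the only component. The points of $E_+$ are regular, so the nonregular points are discrete.

Finally, if the zeros of $e\cdot v$ were not isolated, $e$ would be tangent to $\F$ at every regular point. Then $da/db$ would be a nonzero constant on $E_+$, which contradicts $a\to0$.
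\end{proof}

\section*{Appendix B: On the dependence on the triple}

We prove Lemma \ref{cell}. The globally subanalytic sets form an o-minimal structure \cite{DM}. We use two consequences. A discrete set in this class is finite. Moreover, by $C^1$ cell decomposition, a set in this class with finite fibers over an open box is, over some smaller open box, a finite disjoint union of graphs of $C^1$ maps.

We parametrize the triples analytically by a small box, and we take $l$ in a bounded semialgebraic set containing exactly one representative of each point of $\F_\R/\Gamma^*$. We check that the three sets of Lemma \ref{cell} are globally subanalytic in $(k_1,k_2,e,l)$.

Near a point $p_0\in\R^2$, the spectral subspace of $H(p)$ for the eigenvalues close to $0$ has a real-analytic orthonormal frame $E(p)$. The Hermitian matrix $h(p)=E^*H(p)E$ is analytic, and so is the inverse $R(p)$ of $H(p)$ on the orthogonal complement. The projection on the kernel of $H(p)$ and the generalized inverse of $H(p)$ are
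\[
E\,\Pi(h)\,E^*\qquad\text{and}\qquad R+E\,h^+E^* .
\]
Here $\Pi(h)$ is the projection on $\ker h$ and $h^+$ is the generalized inverse of $h$. Both are semialgebraic functions of $h$. Finitely many such neighborhoods cover all the points $p=l+mk$ which occur.

The recursion of Lemma \ref{red} expresses $v(l)$ and each Taylor coefficient of $T$ at $(l,0)$ as a finite sum of traces. Each is the trace of a product of the projection at $l$, of such generalized inverses, and of differential operators which depend analytically on $(k_1,k_2,e,l)$. After expansion it is a polynomial in analytic functions and in the entries of the matrices $\Pi(h)$ and $h^+$. The coefficients of $\alpha_l$ and $Q_l$ are rational functions of these quantities and of the coefficients of $\sigma$. Hence the three sets are globally subanalytic.

Their fibers are discrete by Lemma \ref{aff}, Proposition \ref{irr} and Lemma \ref{Q}, so they are finite. We apply cell decomposition and pass to a relatively compact smaller box. There the graphs are Lipschitz, and $\alpha_l$ is bounded on the third set because it is continuous at good points. \qed

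\end{document}
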